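\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[text={6in,9in},centering]{geometry}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{den}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sz}{\mathsf{z}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\sS}{\mathsf{s}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The PME on symmetric spaces of arbitrary rank]{The porous medium equation\\[4pt] on symmetric spaces of nonpositive curvature:\\[4pt] sharp asymptotics in arbitrary rank}
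\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the large-time behaviour of nonnegative solutions of the Porous Medium Equation on every non-flat symmetric Cartan-Hadamard manifold. The rank is arbitrary and the data need not be radial. The role of the Barenblatt solutions is taken by an explicit family of solutions supported in confocal paraboloids. Their mass parameter has to depend on the direction, and we compute it from the Helgason-Fourier transform of the datum.

For compactly supported data we locate the free boundary, away from the walls of the Weyl chamber, with an error that tends to zero. We show that the volume of the positivity set is asymptotic to an explicit multiple of $t^{1/(m-1)}$. We also expand the solution at a fixed point up to the constant term, where the datum appears through a relative entropy on the Furstenberg boundary. Convergence in $L^1$ holds for all nonnegative integrable data.
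\end{abstract}

\maketitle

\section{Introduction}
This paper is concerned with nonnegative solutions of the porous medium equation (PME)
\begin{equation}\label{pme}
\begin{cases}
u_t=\Delta u^m & \text{in } X\times\R^+,\\
u(\cdot,0)=u_0 & \text{in } X,
\end{cases}
\end{equation}
where $m>1$ and $X$ is a Cartan-Hadamard manifold. In $\R^n$ every solution of finite mass approaches the Barenblatt solution with the same mass, see \cite{V07}. One would like to know what replaces this theorem in the presence of curvature.

The first answer is due to V\'azquez \cite{V15}. On the hyperbolic space $\mathbb H^n$, $n\ge3$, he proved that for radial, compactly supported data $t\,u^{m-1}$ approaches, near the free boundary, a cone whose radius grows like $\log t$. He left open the sharp behaviour of non-radial solutions. Grillo, Muratori and V\'azquez then considered radial curvatures of order $-r^{2\mu}$, in \cite{GMV1} for $\mu\le1$ and in \cite{GMV2} for $\mu>1$. They obtained upper and lower bounds of the same form, and for $\mu>1$ convergence to a separable solution. In \cite[Section 5]{GMV2} they ask for the exact speed of the free boundary on their manifolds, and conjecture that the volume of the support grows like $t^{1/(m-1)}$, possibly up to logarithmic factors.

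Those works compare $X$ with rotationally symmetric models. This is accurate only if the upper bound on the sectional curvature and the lower bound on the Ricci curvature have the same order. That requirement excludes the basic examples of nonpositive curvature, the \emph{symmetric spaces of rank $\ell\ge2$}, such as $\mathbb H^n\times\R$, $\mathbb H^2\times\mathbb H^2$ or $SL(n,\R)/SO(n)$ with $n\geq3$. There every geodesic lies in a flat plane, and comparison only places the free boundary between a multiple of $\log t$ and a power of $t$. To our knowledge, the one sharper piece of information available is the bound $\|u(t)\|_\infty^{m-1}\le C\,t^{-1}\log t$ of \cite{GM}. For the heat equation, by contrast, the asymptotics on these spaces is known \cite{AJ,APZ,Pa}. It involves a mass that depends on the direction, see \cite{Pa} and, for $\mathbb H^n$, also \cite{CGM}.

\medskip

\noindent{\bf The problem on symmetric spaces and main results.} We treat all non-flat symmetric Cartan-Hadamard manifolds. In polar coordinates a point of $X$ is a pair $(H,b)$, where the radial variable $H$ lies in a cone of $\R^\ell$, the Weyl chamber, and the angular variable $b$ lies in a compact manifold $B$, the Furstenberg boundary. The chamber contains a distinguished vector $\rho$, and $|\rho|^2$ is the bottom of the spectrum of $-\Delta$. Let $u_0$ be bounded and compactly supported.

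\noindent$\bullet$ The support is not asymptotically a ball when $\ell\ge2$. In the variable $H/\log t$ it converges to the part of the chamber inside the \emph{paraboloid} $|\rho||H|+\la\rho,H\ra=1/(m-1)$. We find explicit solutions $U_M$, $M>0$, supported in paraboloids. We prove that in each regular direction $t\,u^{m-1}-t\,U_M^{m-1}$ tends to zero and the two free boundaries merge, provided $M$ is chosen according to an explicit formula that depends on the direction. See Theorems \ref{thm:global}, \ref{thm:front} and \ref{thm:bulk}(i).

\noindent$\bullet$ The volume law has the form predicted in \cite{GMV2}, and it contains no logarithmic factor (Theorem \ref{thm:mass}):
\begin{equation}\label{volume}
\operatorname{Vol}\{u(\cdot,t)>0\}\sim\frac{\|u_0\|_{L^1(X)}}{\Gamma\big(\frac m{m-1}\big)}\,\big(4m|\rho|^2\,t\big)^{\frac1{m-1}}\qquad\text{as } t\to+\infty .
\end{equation}
The geometry enters only through the bottom of the spectrum, and the datum only through its mass. The same theorem gives the $L^1$ profile of every nonnegative solution of finite mass.

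\noindent$\bullet$ Let $\nu_x$ be the harmonic measure on $B$ seen from $x$, and let $\nu$ be its integral against $u_0$. At each fixed point (Theorem \ref{thm:bulk}(ii)),
\begin{equation}\label{entropy}
4m|\rho|^2\,t\,u(x,t)^{m-1}=\frac{\log t}{m-1}-\frac{\ell-1}2\log\log t+C_{X,m}-\Ent(\nu_x|\nu)+o(1),
\end{equation}
where $\Ent$ is the relative entropy and $C_{X,m}$ does not depend on $u_0$.

\noindent$\bullet$ In higher rank the free boundary remembers more about $u_0$ than the $L^1$ profile does. Radial solutions of equal mass merge in $L^1$, but their free boundaries can stay apart (Corollary \ref{cor:memory}).

\medskip

\noindent{\bf Method of proof.} We start from the fact that $\int_0^\infty u^m\,dt$ is the Green potential of $u_0$. Potentials were used for the PME by Pierre \cite{Pi}, for pointwise estimates by Bonforte and V\'azquez \cite{BV}, and on Cartan-Hadamard manifolds in \cite{GMP}. Harmonic functions also select the asymptotic mass in exterior Euclidean domains \cite{BQV}. Here we show that the identity survives a blow-up at the free boundary and determines the limit. The kernel asymptotics of Anker and Ji \cite{AJ} then give the position of the front. Finally, localized barriers built from $U_M$ carry this information inwards, along lines parallel to $\rho$.

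The results are stated in Section \ref{sec:st} and proved in Section \ref{sec:pf}. Section \ref{sec:ex} works out some examples.

\section{Preliminaries and statements of the results}\label{sec:st}

Throughout, $X=X_0\times\R^{n_0}$, where $n_0\ge0$ and $X_0$ is a nontrivial symmetric space of noncompact type. These are exactly the non-flat symmetric Cartan-Hadamard manifolds. We write $n=\dim X$ and $d\mu$ for the volume measure. The symbol $\sim$ means that a ratio tends to $1$, and $\asymp$ that it stays between positive constants. Constants $c,C>0$ may depend on $X$, $m$ and $u_0$. For the structure theory we refer to \cite{H1,H2}.

Write $X=\mathsf G/K$ with base point $o$, where $\mathsf G$ is the product of the connected isometry group of $X_0$ and the translations of $\R^{n_0}$. Let $\fa\cong\R^\ell$ be the tangent space at $o$ of a maximal flat. Let $\Sigma^+$ be the positive roots, $m_\alpha$ their multiplicities and $\Sigma_r^+$ the indivisible ones. Set
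\[
\sw(H):=\min_{\alpha\in\Sigma^+}\la\alpha,H\ra,\qquad \fa^+:=\{\sw>0\},\qquad \rho:=\frac12\sum_{\alpha\in\Sigma^+}m_\alpha\,\alpha\in\fa^+ .
\]
Thus $\sw$ measures the distance to the walls of the chamber $\fa^+$. We shall constantly use the abbreviations
\[
q:=m-1,\qquad \beta:=2|\rho|,\qquad \gamma:=\frac{\ell-1}2,\qquad \omega_0:=\frac\rho{|\rho|}.
\]
We split $H\in\fa$ as $H=z\,\omega_0+y$ with $y\perp\rho$, and we put
\begin{equation}\label{xi}
\sS(H):=\frac{|H|+z}2,\qquad \omega:=\frac H{|H|},\qquad \xi:=\rho+|\rho|\,\omega .
\end{equation}
Then $z\ge0$ on $\overline{\fa^+}$, and
\begin{equation}\label{xi2}
\beta\,\sS(H)=\la\xi,H\ra,\qquad |\xi|^2=2\la\rho,\xi\ra,\qquad \frac{|\xi|^2}{\beta^2}=\frac{\sS(H)}{|H|}=\frac{1+\la\omega_0,\omega\ra}2 .
\end{equation}

\noindent$\bullet$ \emph{Polar coordinates.} Every point is of the form $x=k\exp(H)o$, with $k\in K$ and a unique $H=H(x)\in\overline{\fa^+}$. Moreover $|H|=\dist(x,o)$. The $\mathsf G$-invariant vector distance, defined by $H(o,x)=H(x)$, is $1$-Lipschitz in each variable. Let $B$ be the quotient of $K$ by the centralizer of $\fa$, with invariant probability $db$. If $H\in\fa^+$, the class $b\in B$ of $k$ is unique. For some $c_X>0$ we have
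\begin{equation}\label{vol}
d\mu=c_X\,e^{\beta z}\prod_{\alpha\in\Sigma^+}\big(1-e^{-2\la\alpha,H\ra}\big)^{m_\alpha}\,dH\,db .
\end{equation}
The metric is $dH^2$ plus angular terms with coefficients $\sinh^2\la\alpha,H\ra$. Hence, where $\sw(H)\ge1$, for $C^2$ functions $\phi(H)$ and $\zeta(b)$ there holds
\begin{equation}\label{polar}
\Delta\phi=\Delta_\fa\phi+\beta\,\partial_z\phi+O\big(e^{-\sw(H)}|\nabla\phi|\big),\qquad |\nabla\zeta|+|\Delta\zeta|\le C_\zeta\,e^{-\sw(H)} .
\end{equation}

\noindent$\bullet$ \emph{Horospherical coordinates.} Let $N$ and $\bar N$ be the nilpotent groups associated with $\Sigma^+$ and $-\Sigma^+$. Define $\bar A(x),A(x,b)\in\fa$ by
\[
x\in\bar N\exp(\bar A(x))\,o,\qquad k^{-1}x\in N\exp(A(x,b))\,o .
\]
Both maps are Riemannian submersions onto $\fa$, with $\Delta\bar A=2\rho$ and $\Delta A=-2\rho$. The Poisson kernel is $P(x,b):=e^{2\la\rho,A(x,b)\ra}$, and there is $b_-\in B$ with $2\la\rho,\bar A(x)\ra=-\log P(x,b_-)$. The harmonic measures $\nu_x:=P(x,b)\,db$ are probabilities. If $\zeta$ is continuous on $B$ and $x=(H,b)$, then $\int\zeta\,d\nu_x-\zeta(b)\to0$ as $\sw(H)\to\infty$, uniformly in $b$. The spherical function $\int_Be^{\la\rho+\lambda,A(x,b)\ra}db$ depends only on the Weyl orbit of $\lambda$, and determines it. For $\lambda=0$ we call it $\varphi_0$. It satisfies
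\begin{equation}\label{phi0}
\Delta\varphi_0=-|\rho|^2\varphi_0,\quad |\nabla\varphi_0|\le|\rho|\,\varphi_0,\quad \varphi_0\asymp e^{-\la\rho,H\ra}\prod_{\alpha\in\Sigma_r^+}(1+\la\alpha,H\ra).
\end{equation}

\noindent$\bullet$ \emph{The Green function.} Let $\mathbf c$ be Harish-Chandra's function. We only need that $\mathbf c(-i\rho)=1$, and that on $\overline{\fa^+}$ the function $\mathbf c(-i\lambda)^{-1}$ is the product of $\prod_{\Sigma_r^+}\la\alpha,\lambda\ra$ and a positive continuous function. By \cite{AJ,AO} the heat kernel satisfies
\[
p_s(x,o)\asymp s^{-\frac n2}\,\varphi_0(x)\,e^{-|\rho|^2s-\frac{|H|^2}{4s}}\prod_{\alpha\in\Sigma_r^+}(1+s+\la\alpha,H\ra)^{\frac{m_\alpha+m_{2\alpha}}2-1}
\]
for all $x$ and $s>0$. By \cite[Theorem 5.1.1 and Proposition 2.2.12], see also \cite[Section 2]{APZ},
\[
p_s(x,o)\sim C\,s^{-\frac\ell2}\,\mathbf c\big(-\tfrac{iH}{2s}\big)^{-1}e^{-|\rho|^2s-\la\rho,H\ra-\frac{|H|^2}{4s}}\qquad\text{as } \sw(H)\to\infty,\ |H|=O(s).
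\]
Both formulas keep their form under multiplication by a Euclidean heat kernel, so the flat factor is allowed. We integrate in $s$ by Laplace's method, the critical point being $s=|H|/\beta$. For the Green function $G$ this gives
\begin{align}
G(x,o)&\asymp\varphi_0(x)\,|H|^{-\gamma-|\Sigma_r^+|}\,e^{-|\rho||H|}&&\text{for } |H|\ge1,\label{G1}\\
G(x,o)&\sim C\,\mathbf c(-i|\rho|\omega)^{-1}\,|H|^{-\gamma}\,e^{-\beta\sS(H)}&&\text{as } \sw(H)\to\infty,\label{G2}
\end{align}
as in \cite{AJ}. Here $C$ depends only on $X$.

\noindent$\bullet$ \emph{Standard facts on the PME.} We use the following, see \cite{V07,GM,GMP,GMV1}. For $0\le u_0\in L^1(X)$, problem \eqref{pme} has a unique weak solution. The flow preserves mass and contracts $L^1$ distances, and $\|u(t)\|_\infty\to0$. Bounded, compactly supported data give bounded solutions whose support is compact on bounded time intervals. Weak solutions obey the comparison principle on bounded cylinders. Bounded ones satisfy interior H\"older estimates \cite{DGV} and are smooth where positive. Finally, by the B\'enilan-Crandall inequality \cite{BC},
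\begin{equation}\label{BC}
t\mapsto t\,u(x,t)^q\quad\text{is nondecreasing.}
\end{equation}
In particular $\{u(\cdot,t)>0\}=\{T<t\}$, where $T(x):=\inf\{t>0:u(x,t)>0\}$ is the \emph{arrival time}.

\subsection{Statements of the main results}

We first introduce the profiles.

\begin{den}\label{def:U}
For $M,t>0$ let $\sigma=\sigma_M(t)>0$ be given by
\[
\int_0^\sigma s^{q\gamma}e^{q\beta s}\,ds=\frac{(\kappa M)^q\,t}{q\beta},\qquad\text{where}\quad \kappa:=\frac{\beta\,(m\beta^2)^{1/q}}{c_X\,\Gamma(m/q)}\Big(\frac\beta{4\pi}\Big)^{\gamma}.
\]
The \emph{paraboloidal profile} of mass $M$ is
\[
U_M(H,t):=\Big[\frac qm\,\dot\sigma\,\Big(\sigma-z-\frac{|y|^2}{4\sigma}\Big)\Big]_+^{1/q},\qquad H\in\fa .
\]
We also set $U_0:=0$.
\end{den}

The support of $U_M$ is $\{\sS(H)\le\sigma\}$, a solid paraboloid with focus at the origin and axis $\rho$. We shall check that $U_M(\bar A(x),t)$ solves the PME exactly. On $\mathbb H^n$ it is, up to a time shift, the horospherical wave of \cite{V15}. Solutions with quadratic pressure are classical in $\R^n$, see \cite{DM} and the references there.

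For unit vectors $\omega\in\fa^+$ and $b\in B$ define
\begin{equation}\label{M}
\begin{gathered}
\widehat u_0(\omega,b):=\int_Xu_0(x)\,e^{\la\rho+|\rho|\omega,\,A(x,b)\ra}\,d\mu(x),\\
\sM(\omega,b):=\Big(\frac{1+\la\omega_0,\omega\ra}2\Big)^{\gamma+\frac mq}\,\frac{\widehat u_0(\omega,b)}{\mathbf c(-i|\rho|\omega)} .
\end{gathered}
\end{equation}
The first function is the Helgason-Fourier transform of $u_0$ at an imaginary frequency of length $|\rho|$. In the direction of $\rho$ we get
\[
f(b):=\sM(\omega_0,b)=\int_Xu_0(x)\,P(x,b)\,d\mu(x),\qquad \int_Bf\,db=\int_Xu_0\,d\mu .
\]
We set $\nu:=f\,db$ and $\Ent(\nu_x|\nu):=\int_B\log\big(P(x,b)/f(b)\big)\,d\nu_x(b)$.

Unless otherwise stated, \emph{$u$ is the solution of \eqref{pme} with a nonnegative, nontrivial, bounded and compactly supported datum}. Then $\sM$ is continuous and positive. We always denote by $(H,b)$ the polar coordinates of $x$, and $\omega,\xi$ are as in \eqref{xi}.

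\begin{thm}[Global estimates]\label{thm:global}
Let
\[
\Lambda:=\frac{\log t}q-\beta\,\sS(H)-\gamma\log(1+|H|)+\sum_{\alpha\in\Sigma_r^+}\log\frac{1+\la\alpha,H\ra}{1+|H|}.
\]
Then
\begin{equation}\label{harnack}
c\,(\Lambda-C)_+\le t\,u(x,t)^q\le C\,(\Lambda+C)_+\qquad\forall x\in X,\ t\ge1 .
\end{equation}
Moreover, for all large $t$,
\begin{equation}\label{uniform}
\sup_{x\in X}\big|t\,u(x,t)^q-t\,U_1(H,t)^q\big|\le C\log\log t ,
\end{equation}
and this order cannot be improved if $\ell\ge2$.
\end{thm}

Estimate \eqref{harnack} is a global Harnack principle in the sense of \cite{GMV1,GMV2}. The two functions compared in \eqref{uniform} have maxima of order $\log t$. In the next theorems the errors tend to zero.

\begin{den}\label{def:wave}
Let $h$ be a positive harmonic function on $X$. An \emph{entire wave with potential $h$} is a continuous weak solution $w\ge0$ of the PME in $X\times\R^+$ such that, for some $C>0$,
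\[
\int_0^\infty w(x,t)^m\,dt=h(x),\qquad t\,w(x,t)^q\le C\log_+\!\big(C\,t^{1/q}h(x)\big).
\]
\end{den}

\begin{thm}[The free boundary]\label{thm:front}
Let $g:=\int_XG(\cdot,x')\,u_0(x')\,d\mu(x')$.

\noindent(i) Let $\phi_j\in\mathsf G$ with $\phi_jo\to\infty$, and set $\varepsilon_j:=g(\phi_jo)$. Assume, as is true along a subsequence, that $\varepsilon_j^{-1}g\circ\phi_j\to h$ locally uniformly. Then there is a unique entire wave $w$ with potential $h$, and
\[
u_j(x,t):=\varepsilon_j^{-1}\,u(\phi_jx,\varepsilon_j^{-q}t)\longrightarrow w(x,t)
\]
locally uniformly in $X\times\R^+$. On each compact set disjoint from the support of $w$, $u_j$ vanishes for large $j$.

\noindent(ii) As $\sw(H)\to\infty$, uniformly in $b$,
\begin{equation}\label{arrival}
\frac{\log T(x)}q=\beta\,\sS(H)+\gamma\log\sS(H)-\log\big(\kappa\,\sM(\omega,b)\big)+o(1).
\end{equation}
Moreover, uniformly as long as $t/T(x)$ stays bounded,
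\begin{equation}\label{layer}
t\,u(x,t)^q=\frac1{mq|\xi|^2}\,\log_+\frac t{T(x)}+o(1).
\end{equation}
\end{thm}

\begin{thm}[Mass and volume]\label{thm:mass}
The volume law \eqref{volume} holds. Moreover, for every nonnegative $u_0\in L^1(X)$,
\begin{equation}\label{L1}
\lim_{t\to+\infty}\int_X\big|u(x,t)-U_{f(b)}(H,t)\big|\,d\mu(x)=0 .
\end{equation}
\end{thm}

To describe the interior of the support, move $H$ parallel to $\rho$ until it leaves the support of $U_1(\cdot,t)$. That is, set
\[
H^*:=H+\Big(\sigma_1-z-\frac{|y|^2}{4\sigma_1}\Big)_+\omega_0,\qquad \omega^*:=\frac{H^*}{|H^*|}.
\]

\begin{thm}[The interior]\label{thm:bulk}
Let $t\to+\infty$.

\noindent(i) Uniformly for $b\in B$ and for $H/\log t$ in compact subsets of $\fa^+$,
\[
t\,u(x,t)^q-t\,U_{\sM(\omega^*,b)}(H,t)^q\longrightarrow0 .
\]

\noindent(ii) Formula \eqref{entropy} holds locally uniformly in $x$, with a constant $C_{X,m}$ that depends only on $X$ and $m$. It remains true if $u(x,t)$ is replaced by $\|u(t)\|_\infty$ and $\Ent(\nu_x|\nu)$ by $\inf_{x\in X}\Ent(\nu_x|\nu)$.
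\end{thm}

\section{Proofs of the results}\label{sec:pf}

We work with the logarithmic time $\tau:=\log t$ and the rescaled pressure $V:=\frac mq\,t\,u^q$. By \eqref{BC}, $V$ is nondecreasing in $\tau$. Where it is positive it solves
\[
\cN[V]:=V_\tau-qV\Delta V-|\nabla V|^2-V=0 .
\]
For a compact set $D\subset X\times(-\infty,\bar\tau]$, let $\partial'D$ be its boundary relative to $X\times(-\infty,\bar\tau]$. We need three preliminary lemmas. Each statement with a double sign stands for two statements.

\begin{lem}\label{lem:comp}
Let $Y>0$ be of class $C^2$ near $D$. If $\pm\cN[Y]>0$ on $D$ and $\pm(Y-V)>0$ on $\partial'D$, then $\pm(Y-V)>0$ on $D$.
\end{lem}
\begin{proof}
Otherwise take a point of $D$ with least $\tau$ where the conclusion fails. It is not on $\partial'D$, so $V=Y>0$ there and $V$ is smooth nearby. At that point $\nabla Y=\nabla V$, $\pm\Delta(Y-V)\ge0$ and $\pm(Y-V)_\tau\le0$. Hence $\pm\cN[Y]\le0$, a contradiction.
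\end{proof}

\begin{lem}\label{lem:geo}
(i) Let $\sw(H_j)\to\infty$ and let $k_j\in K$ have class $b_j$. Then, locally uniformly in $x,x'\in X$,
\[
H\big(x',k_j\exp(H_j)x\big)=H_j+\bar A(x)-A(x',b_j)+o(1).
\]

\noindent(ii) There is a smooth Lipschitz map $\sH=\sz\,\omega_0+\sy:X\to\fa$, with $\sy\perp\rho$, such that $\Delta\sH=2\rho$. The difference $\sH-H$ is bounded and tends to $0$ as $\sw(H)\to\infty$. Moreover $\beta\,\sz(x)-\int_B\log P(x,b)\,d\nu_x(b)$ is constant.

\noindent(iii) There is a smooth function $\psi$ on $X$ with $|\nabla\psi|\le C$, $-C\le\Delta\psi\le-c$, $g\asymp e^\psi$ and $\Lambda=\tau/q+\psi+O(1)$.
\end{lem}
\begin{proof}
(i) Write $x=\bar n\exp(\bar A(x))o$, $k_j^{-1}x'=n_j\exp(A(x',b_j))o$ and $H_j':=H_j+\bar A(x)$. The elements $\bar n\in\bar N$ and $n_j\in N$ stay in compact sets. Hence $\exp(H_j)\,\bar n\exp(-H_j)$ and $\exp(-H_j')\,n_j^{-1}\exp(H_j')$ tend to the identity. By invariance and the Lipschitz property, the vector distance equals
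\[
H\big(k_j^{-1}x',\exp(H_j')o\big)+o(1)=H\big(\exp(A(x',b_j))o,\exp(H_j')o\big)+o(1).
\]
This is the claim.

(ii) Let $\sH_0(x):=\int_K\bar A(kx)\,dk$. This is the first moment function used in limit theorems for random walks, cf.~\cite{Vo}. It is smooth, Lipschitz and $K$-invariant, and $\Delta\sH_0=2\rho$. Its flat component equals that of $H$. The remaining directions of $\fa$ are spanned by highest weights $\lambda$ of finite-dimensional spherical representations \cite[Chapter V]{H1}. In such a representation choose a scalar product for which $K$ is unitary and the transvections through $o$ are self-adjoint. Let $v$ be a unit highest weight vector, and $\Pi$ the projection onto the $\lambda$-weight space. Adjoints of elements of $\bar N$ lie in $N$ and fix $v$. Therefore
\[
\big\la\lambda,\bar A(k\exp(H)o)-H\big\ra=\log\big\|e^{-\la\lambda,H\ra}\exp(H)\,k^{-1}v\big\| .
\]
For $H\in\overline{\fa^+}$ the right-hand side lies between $\log\|\Pi k^{-1}v\|$ and $0$, and it tends to the former as $\sw(H)\to\infty$. The function $\|\Pi k^{-1}v\|^2$ is real analytic and not identically zero on the connected group $K$, so its logarithm is integrable. Thus $\sH_0-H$ is bounded and tends to a constant vector $H_\infty$ as $\sw(H)\to\infty$. We set $\sH:=\sH_0-H_\infty$.

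Next, $2\la\rho,\sH_0\ra=-\int_B\log P\,db$. Since $-\rho$ is in the Weyl orbit of $\rho$, we have $\int_BP^s\,db=\int_BP^{1-s}\,db$ for all $s$. Differentiating at $s=0$ gives $-\int_B\log P\,db=\int_BP\log P\,db$.

(iii) For $R\geq1$ let $\varrho:=(R^2+|H|^2)^{1/2}$. This is a smooth convex function on $X$ with $|\nabla\varrho|\le1$ and $0\le\Delta\varrho\le C$. Put $p:=\gamma+|\Sigma_r^+|$ and $\psi:=\log\varphi_0-|\rho|\varrho-p\log\varrho$. By \eqref{phi0}, $|\nabla\psi|\le C$ and $-C\le\Delta\psi\le-|\rho|^2+p/R^2$, and we fix $R$ large. The last two claims follow from \eqref{phi0}, \eqref{G1} and Harnack's inequality, since $g$ is continuous and positive.
\end{proof}

For the profile $U_M$ we write
\[
a:=t\,\dot\sigma,\qquad F_M:=\sigma-z-\frac{|y|^2}{4\sigma},\qquad \cV_M:=a\,F_M,
\]
so that $\frac mq\,t\,U_M^q=(\cV_M)_+$. Note that
\begin{equation}\label{factor}
F_M=\big(\sigma-\sS(H)\big)\Big(1+\frac{|H|-z}{2\sigma}\Big).
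\end{equation}
If $H\in\overline{\fa^+}$ and $F_M\ge0$, then $|H|\le2\sigma$ and the second factor lies in $[1,2]$.

\begin{lem}\label{lem:U}
(i) The function $\cV_M$ solves $\cN[\cV_M]=0$ on $\fa\times\R$, with $\Delta$ replaced by $\Delta_\fa+\beta\partial_z$. Consequently $U_M(\bar A(x),t)$ is a weak solution of the PME on $X\times\R^+$. Moreover $U_M$ is nondecreasing in $M$, and
\begin{equation}\label{massU}
c_X\int_\fa U_M\,e^{\beta z}\,dH=M .
\end{equation}

\noindent(ii) Let $\tau\to\infty$, with $M$ in a compact subset of $\R^+$ and $|H|=O(\tau)$. Then $\nabla\cV_M$ and $\partial_\tau\cV_M$ are bounded, and
\begin{gather}
\sigma^\gamma e^{\beta\sigma}\sim\kappa M\,t^{1/q},\qquad a=\frac1{q\beta}\Big(1-\frac\gamma{\beta\sigma}\Big)+O(\sigma^{-2}),\label{sigma}\\
\cV_M-\cV_1=\frac{\log M}{q\beta^2}\Big(1+\frac{|y|^2}{4\sigma_1^2}\Big)+o(1).\label{shift}
\end{gather}
\end{lem}
\begin{proof}
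By definition $\sigma_\tau=a$ and
\[
a=\frac{(\kappa M)^q}{q\beta}\,e^\tau\sigma^{-q\gamma}e^{-q\beta\sigma}=\int_0^\sigma\Big(1-\frac s\sigma\Big)^{q\gamma}e^{-q\beta s}\,ds .
\]
The first expression gives $a_\tau/a=1-qa(\beta+\gamma/\sigma)$. On the other hand,
\[
(\Delta_\fa+\beta\partial_z)\cV_M=-a\Big(\beta+\frac\gamma\sigma\Big),\qquad \partial_\tau\cV_M-a_\tau F_M=a^2\Big(1+\frac{|y|^2}{4\sigma^2}\Big)=|\nabla\cV_M|^2 .
\]
These identities give the equation. Since $U_M$ is locally absolutely continuous in time and $U_M^m\in C^1\cap W^{2,1}_{\rm loc}$, we obtain a weak solution. Both $a$ and $F_M$ increase with $\sigma$, and $\sigma$ increases with $M$. To get \eqref{massU}, integrate first in $z$ and then in $y$:
\[
\int_\fa(F_M)_+^{1/q}\,e^{\beta z}\,dH=\Gamma(m/q)\,\beta^{-m/q}\,(4\pi\sigma/\beta)^\gamma\,e^{\beta\sigma}.
\]
The two expressions for $a$ yield \eqref{sigma}. Hence $\sigma\sim\tau/(q\beta)$ and $\sigma_M-\sigma_1\to\beta^{-1}\log M$. Also $a_\tau$, and the difference between the values of $a$ for the masses $M$ and $1$, are $O(\tau^{-2})$. The rest of (ii) follows.
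\end{proof}

\subsection{The Green potential and the global estimates}

Let $W(x,t):=\int_0^tu(x,s)^m\,ds$. Then $W(\cdot,t)$ has compact support and $\Delta W=u(t)-u_0$. Hence $g-W(\cdot,t)$ is the Green potential of $u(t)$. This potential tends to zero as $t\to\infty$, because $u(t)$ is bounded in $L^1$ and tends to $0$ in $L^\infty$, while $G$ is locally integrable and vanishes at infinity. Therefore
\begin{equation}\label{identity}
g(x)=\int_0^\infty u(x,t)^m\,dt=\Big(\frac qm\Big)^{m/q}\int_\R e^{-s/q}\,V(x,s)^{m/q}\,ds .
\end{equation}

\begin{lem}\label{lem:zero}
There is $c_0=c_0(X,m)>0$ with the following property. If $r\le1$, and if $u_0=0$ and $W(\cdot,t_1)\le c_0\,r^{2m/q}\,t_1^{-1/q}$ in the ball $B_r(x_1)$, then $u(x_1,t)=0$ for $t\le t_1$.
\end{lem}
\begin{proof}
Let $\overline W:=\lambda\,(2t_1-t)^{-1/q}\dist(\cdot,x_1)^{2m/q}$. In $B_1(x_1)$ we have
\[
0\le\Delta\overline W\le C\lambda\,(2t_1-t)^{-1/q}\dist(\cdot,x_1)^{2/q},
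\]
so $\overline W_t\ge(\Delta\overline W)^m$ for a small $\lambda=\lambda(X,m)$. With $c_0:=2^{-1/q}\lambda$ we have $W\le\overline W$ on the parabolic boundary of $B_r(x_1)\times(0,t_1]$. Inside this cylinder $\Delta W=u$ is H\"older continuous, so $W$ is $C^2$ in space and $W_t=(\Delta W)^m$. At a positive maximum of $W-\overline W-\epsilon t$ we would get $0\le\Delta W\le\Delta\overline W$ and $W_t>\overline W_t$, which is impossible. Thus $W(x_1,t_1)\le\overline W(x_1,t_1)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
By Lemma \ref{lem:geo}(iii) we may redefine $\Lambda:=\tau/q+\psi$. Then $t^{1/q}g\asymp e^\Lambda$.

\emph{The upper bound.} If $\tau\ge0$ and $\Lambda\le-C_0$ with $C_0$ large, then $x$ is far from the support of $u_0$ and $t^{1/q}g$ is small in $B_1(x)$. Since $W\le g$, Lemma \ref{lem:zero} gives
\begin{equation}\label{zero}
V=0\qquad\text{on } \{\tau\ge0,\ \Lambda\le-C_0\}.
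\end{equation}
By \eqref{identity} and monotonicity, $V^{m/q}\le Ce^\Lambda$. So $V$ is bounded on $\{\Lambda\le0\}$, and also at $\tau=0$. For $Y:=\lambda\Lambda+L$, with constants $\lambda$ and $L$,
\begin{equation}\label{NY}
\cN[Y]=\lambda/q-Y\,(1+q\lambda\Delta\psi)-\lambda^2|\nabla\psi|^2 .
\end{equation}
Choose $\lambda$ with $q\lambda\Delta\psi\le-2$, and then $L$ large. Lemma \ref{lem:comp} gives $V\le Y$ on $\{\Lambda\ge0,\ \tau\ge0\}$. Together with \eqref{zero}, this proves the upper bound in \eqref{harnack}.

\emph{The lower bound.} We claim that $V\ge c_1>0$ on $\{\Lambda\ge L\}$ for some large $L$. Suppose first that $\psi(x)\le-C_0$ and $\Lambda(x,\tau)\ge0$. By \eqref{zero}, $V(x,s)=0$ for $s\le-q(\psi(x)+C_0)$. Split the last integral in \eqref{identity} at $s=\tau$. Use monotonicity on the first part and the upper bound on the second. After division by $e^{\psi(x)}$ we obtain
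\[
c\le C\,V(x,\tau)^{m/q}+C\,e^{-\Lambda}(1+\Lambda)^{m/q},
\]
which gives the claim at these points. The remaining points form a compact set. On it $V\ge c$ for large $\tau$, by \eqref{identity}, monotonicity and continuity. As $\psi$ is bounded above, the claim follows.

Now take $Y:=c_1/2+\lambda(\Lambda-L)$ with $\lambda>0$ small. By \eqref{NY}, $\cN[Y]<0$ on $\{\Lambda\ge L\}$. Hence $V\ge Y$ there, and \eqref{harnack} is proved.

\emph{Proof of \eqref{uniform}.} As $M\to\infty$, $U_M(\cdot,1)\to\infty$ locally uniformly. So there is $\overline M$ such that $u(x,1)\le U_{\overline M}(\bar A(k^{-1}x),1)$ for all $x\in X$ and $k\in K$. By comparison this inequality persists for $t\ge1$. Evaluating at $x=k\exp(H)o$, we get
\begin{equation}\label{above}
V(x,\tau)\le\big(\cV_{\overline M}(H,\tau)\big)_+\qquad\forall\tau\ge0 .
\end{equation}
By \eqref{shift}, $V\le(\cV_1)_++C$ for large $\tau$.

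For the reverse inequality set
\[
Z:=\cV_1(\sH(x),\tau)-L_1\log\tau-L_2,\qquad Y:=Z-\lambda\log Z,
\]
in the region $D:=\{Z\ge L,\ \tau\ge\tau_0\}$. We choose the positive constants in the order $\lambda,L,L_1,\tau_0,L_2$, with $\tau_0\ge L_1$ large. In $D$ we have $|\sH|\le C\tau$. Lemmas \ref{lem:geo} and \ref{lem:U} then give
\[
Z\le C\tau,\qquad |\nabla Z|+|Z_\tau|\le C,\qquad |1+q\Delta Z|\le C/\tau,
\]
with $C$ independent of these constants. Let $L\geq1$ be so large that $Z\ge\lambda$ and $Z/2\le Y\le Z$ in $D$. Then $1+q\Delta Y\ge\lambda/Z-C/\tau$. Hence $\cN[Y]\le C-\lambda/2<0$ if $\lambda$ is large.

On $\{Z=L\}$ we have $\cV_1(H,\tau)\ge L_1\log\tau-C$. By \eqref{factor} and \eqref{sigma},
\[
\Lambda\ge\beta\big(\sigma_1-\sS(H)\big)-C\log\tau\ge(cL_1-C)\log\tau .
\]
So \eqref{harnack} gives $V>L\ge Y$ there if $L_1$ and $\tau_0$ are large. Finally, choose $L_2$ so that $D$ has no point with $\tau=\tau_0$. Lemma \ref{lem:comp} gives $V\ge Y$ in $D$. Hence $V\ge\cV_1(H,\tau)-C\log\tau$ in $D$. Outside $D$ this is trivial, and \eqref{uniform} follows.

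If $\ell\ge2$, take $H\in\partial\fa^+$ with $\beta(\sigma_1-\sS(H))=\frac12\log\tau$. Then $\cV_1\ge c\log\tau$. On the other hand $\Lambda\le-\frac12\log\tau+C$, so $V=0$ for large $\tau$. Thus the order in \eqref{uniform} is optimal.
\end{proof}

\subsection{Entire waves, the free boundary and the volume}

\begin{lem}\label{lem:liouville}
For each positive harmonic function $h$ there is at most one entire wave with potential $h$. Let $\xi\in\fa\setminus\{0\}$ satisfy $|\xi|^2=2\la\rho,\xi\ra$, and let $h=e^{-\la\xi,\bar A\ra}$. Then the wave exists and is given by
\begin{equation}\label{plane}
t\,w^q=\frac1{m|\xi|^2}\,\log_+\!\big(c_\xi\,t^{1/q}h\big),\qquad c_\xi:=\frac{(m|\xi|^2)^{m/q}}{m\,\Gamma(m/q)} .
\end{equation}
\end{lem}
\begin{proof}
Let $w_1,w_2$ be two waves and $W_i:=\int_0^tw_i^m\,ds$. On each compact set $w_i$ vanishes for small $t$. Hence $\Delta W_i=w_i$, and $W_i$ is $C^2$ in space. Fix $\delta,\eta,t_1>0$ and set, for $0\le t\le t_1$,
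\[
Z(x,t):=W_1(x,t)-W_2(x,t+\delta)-\eta\,h(x).
\]
Then $Z(\cdot,0)<0$, and by Definition \ref{def:wave}
\[
Z\le\int_\delta^\infty w_2^m\,ds-\eta h\le C_\delta\,(1+\log_+h)^{m/q}-\eta h .
\]
So $Z$ is bounded above, and $h$ is bounded on $\{Z>0\}$. Therefore $w_1$ is bounded on that set as well, and there
\[
Z_t=w_1(t)^m-w_2(t+\delta)^m\le C_1\big(w_1(t)-w_2(t+\delta)\big)_+=C_1\,(\Delta Z)_+ .
\]
Take $\varrho$ as in the proof of Lemma \ref{lem:geo}, and $C_2>C_1\sup\Delta\varrho$. If $Z$ were positive somewhere, then for small $\epsilon$ the function $Z-\epsilon(\varrho+C_2t)$ would attain a positive maximum. At that point $\epsilon C_2\le Z_t\le\epsilon C_1\Delta\varrho$, which is false. Hence $Z\le0$. Letting $\eta,\delta\to0$ gives $W_1\le W_2$, and by symmetry $w_1=w_2$.

For $h=e^{-\la\xi,\bar A\ra}$ we have $|\nabla\log h|^2=-\Delta\log h=|\xi|^2$. Thus $(q|\xi|^2)^{-1}\log(c_\xi t^{1/q}h)$ is annihilated by $\cN$, and \eqref{plane} defines a weak solution. The substitution $s=\log(c_\xi t^{1/q}h)$ gives
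\[
\int_0^\infty w^m\,dt=q\,c_\xi\,h\,(m|\xi|^2)^{-m/q}\int_0^\infty s^{m/q}e^{-s}\,ds=h.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:front} and \ref{thm:mass}]
\emph{Step 1: convergence to a wave.} The functions $g_j:=\varepsilon_j^{-1}g\circ\phi_j$ are positive and equal $1$ at $o$. On any given ball they are harmonic for large $j$. So a subsequence converges, by Harnack's inequality. By \eqref{harnack}, on any given ball and for large $j$,
\[
t\,u_j^q\le C\log_+\!\big(C\,t^{1/q}g_j\big)\qquad\forall t>0 .
\]
The times $\varepsilon_j^{-q}t<1$ cause no problem, since $u_j$ then vanishes on the ball. By the H\"older estimates, every subsequence of $u_j$ has a further subsequence converging locally uniformly to a weak solution $w$. This limit obeys the same bound with $h$ in place of $g_j$. By \eqref{identity}, $\int_0^\infty u_j^m\,dt=g_j$, and the bound allows us to pass to the limit in this identity. Hence $w$ is an entire wave with potential $h$. By Lemma \ref{lem:liouville} it is unique, and the whole sequence converges.

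Let $(x_1,t_1)$ lie outside the support of $w$. Since $w$ inherits \eqref{BC}, it vanishes in $\overline{B_{2r}(x_1)}\times(0,t_2]$ for some $r\le1$ and $t_2>t_1$. Then $\int_0^{t_2}u_j^m\,dt\to0$ uniformly in that ball. By Lemma \ref{lem:zero}, $u_j=0$ in $B_r(x_1)\times(0,t_2]$ for large $j$. This proves Theorem \ref{thm:front}(i).

\emph{Step 2: regular directions.} Let $\phi_j=k_j\exp(H_j)$ and $x_j=\phi_jo$, with $\sw(H_j)\to\infty$. We may assume that the corresponding vectors $\xi_j$ converge to some $\xi$. For bounded $H'$ we have $\beta\sS(H_j+H')=\beta\sS(H_j)+\la\xi_j,H'\ra+o(1)$. The other factors in \eqref{G2} change by $1+o(1)$ under this shift. Lemma \ref{lem:geo}(i) therefore gives, locally uniformly in $x$,
\[
g(\phi_jx)\sim G(x_j,o)\,\widehat u_0(\omega_j,b_j)\,e^{-\la\xi,\bar A(x)\ra}.
\]
So $h=e^{-\la\xi,\bar A\ra}$, and the limit wave is \eqref{plane}. It reaches $o$ at time $c_\xi^{-q}$. By Step 1,
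\[
T(x_j)^{-1/q}\sim c_\xi\,g(x_j),
\]
and \eqref{layer} holds. Now insert \eqref{G2} and use \eqref{xi2} and \eqref{M}. We obtain \eqref{arrival} with $\sM$ replaced by $\kappa_0\sM$, for a constant $\kappa_0=\kappa_0(X,m)>0$. Step 3 will show that $\kappa_0=1$.

We record a consequence. Let $\tau\to\infty$, with $H/\tau$ in a compact subset of $\fa^+$ and $F_1(H,\tau)$ bounded. Put $M:=\kappa_0\sM(\omega,b)$. The second factor in \eqref{factor} is then $\beta^2/|\xi|^2+o(1)$. So \eqref{sigma} and \eqref{layer} give
\begin{equation}\label{frontV}
\frac1q\log\frac t{T(x)}=\beta\big(\sigma_M-\sS(H)\big)+o(1),\qquad V=(\cV_M)_++o(1).
\end{equation}

\emph{Step 3: mass and volume.} Introduce the variables $s:=F_1(H,\tau)$ and $y':=y/\sqrt{\sigma_1}$. By \eqref{sigma},
\[
t^{-1/q}\,c_X\,e^{\beta z}\,dH=\big(1+o(1)\big)\,c_X\,\kappa\,e^{-\beta s-\beta|y'|^2/4}\,ds\,dy',
\]
where $o(1)$ depends only on $t$. For fixed $(s,y',b)$ we have $H/\tau\to\omega_0/(q\beta)$. So the product in \eqref{vol}, which is at most $1$, tends to $1$. By \eqref{frontV} and \eqref{shift},
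\[
t^{1/q}\big(u-U_{\kappa_0f(b)}\big)\to0,\qquad \frac1q\log\frac t{T(x)}\to\beta s+\log\big(\kappa_0f(b)\big).
\]
By \eqref{above} and \eqref{shift}, both $t^{1/q}u$ and $t^{1/q}U_{\kappa_0f(b)}$ are at most $C(s+C)_+^{1/q}$ for $H\in\fa^+$. Dominated convergence shows that $\|u-U_{\kappa_0f}\|_{L^1(X)}\to0$. In view of \eqref{massU}, it also shows that $\|U_{\kappa_0f}\|_{L^1(X)}\to\kappa_0\int_Bf\,db$. The mass of $u$ is $\int_Bf\,db$, so $\kappa_0=1$. This completes the proof of Theorem \ref{thm:front}, and proves \eqref{L1} for our data. Dominated convergence also gives
\begin{align*}
t^{-1/q}\,\mu\{T<t\}&\longrightarrow c_X\,\kappa\int_B\int_{\R^{\ell-1}}\int_{-\beta^{-1}\log f(b)}^\infty e^{-\beta s-\beta|y'|^2/4}\,ds\,dy'\,db\\
&=\frac{(m\beta^2)^{1/q}}{\Gamma(m/q)}\int_Bf\,db ,
\end{align*}
which is \eqref{volume}.

Finally, let $u_0$ and $\tilde u_0$ be nonnegative and integrable. By \eqref{vol}, \eqref{massU} and monotonicity in $M$,
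\[
\|U_f-U_{\tilde f}\|_{L^1(X)}\le\|f-\tilde f\|_{L^1(B)}\le\|u_0-\tilde u_0\|_{L^1(X)} .
\]
Since the flow is an $L^1$ contraction, \eqref{L1} extends to all such data by density.
\end{proof}

\subsection{Asymptotics inside the support}

We now carry \eqref{frontV} inwards. The next lemma shows that, on the sides of a region of size $\tau$, it is enough to know $V$ up to a constant factor.

\begin{lem}\label{lem:loc}
Let $\tau_j\to\infty$, and let $D_j\subset X\times(-\infty,\tau_j]$ be compact sets containing points $(x_j,\tau_j)$. Let $Y=Y_j>0$ and $\chi=\chi_j$ be of class $C^2$ near $D_j$, with $\chi(x_j,\tau_j)=0$. Assume that in $D_j$, uniformly in $j$,
\begin{gather}
|\nabla Y|\le C,\quad 2|Y_\tau|\le Y\le C\tau_j,\quad V\asymp Y,\quad \pm\cN[Y]\ge-o(1)\,Y/\tau_j,\label{hypY}\\
0\le\chi\le1,\quad |\nabla\chi|+|\chi_\tau|\le C/\tau_j,\quad \Delta\chi\le C/\tau_j^2 .\label{hypchi}
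\end{gather}
Assume also that at each point of $\partial'D_j$ either $\chi\ge c$ or $\pm(Y-V)\ge0$. Then $\pm(Y-V)(x_j,\tau_j)\ge-o(1)$.
\end{lem}
\begin{proof}
For any $C^2$ function $\theta$, a direct computation gives
\begin{align*}
e^{-2\theta}\cN[e^\theta Y]={}&\cN[Y]+(1-e^{-\theta})(Y-Y_\tau)+e^{-\theta}Y\theta_\tau\\
&-2mY\la\nabla Y,\nabla\theta\ra-qY^2\Delta\theta-mY^2|\nabla\theta|^2 .
\end{align*}
Fix $\epsilon>0$ and take $\theta:=\pm(\epsilon/\tau_j+\lambda\chi^3)$. Since $V\asymp Y$, we can fix $\lambda\ge1$ so that $\pm(e^\theta Y-V)>0$ on $\partial'D_j$. By \eqref{hypchi}, $|\theta_\tau|+|\nabla\theta|\le C\chi/\tau_j$ and $\pm\Delta\theta\le C\chi/\tau_j^2$. Hence
\[
\pm e^{-2\theta}\cN[e^\theta Y]\ge Y\Big[c\Big(\frac\epsilon{\tau_j}+\chi^3\Big)-\frac{C\chi}{\tau_j}-\frac{o(1)}{\tau_j}\Big].
\]
Young's inequality gives $\chi/\tau_j\le\tau_j^{-1/3}(\chi^3+1/\tau_j)$. So the right-hand side is positive for large $j$. By Lemma \ref{lem:comp}, $\pm(e^\theta Y-V)>0$ in $D_j$. At $(x_j,\tau_j)$ we have $|e^\theta Y-Y|\le C\epsilon$, and $\epsilon$ is arbitrary.
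\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bulk}(i)]
It suffices to consider sequences $\tau_j\to\infty$ and $x_j=(H_j,b_j)$ along which $H_j/\tau_j$ converges in $\fa^+$, $b_j\to b_\infty$, $\omega_j^*\to\omega_\infty\in\fa^+$, and $F_1(H_j,\tau_j)$ has a limit in $[-\infty,+\infty]$. If this limit is $-\infty$, both functions vanish for large $j$, by \eqref{above} and \eqref{shift}. If it is finite, the claim follows from \eqref{frontV} and \eqref{shift}. Suppose that it is $+\infty$.

Fix $\delta\in(0,1)$. Let $M_\infty:=\sM(\omega_\infty,b_\infty)$ and $Y:=\cV_{e^{\pm\delta}M_\infty}(H,\tau)$. For small $\eta>0$, take a smooth function $\zeta\ge0$ on $B$ which vanishes near $b_\infty$ and exceeds $1$ outside the $\eta$-neighbourhood of $b_\infty$. Write $H_j=z_j\omega_0+y_j$ and set
\[
\chi:=\frac{|y-y_j|^2}{\tau_j^2}+\frac{(z_j-z)_+^3}{\tau_j^3}+\frac{\tau_j-\tau}{\tau_j}+\zeta(b),\qquad D_j:=\{\tau\le\tau_j,\ \chi\le\eta,\ Y\ge L\}.
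\]
This is a thin tube around the segment from $H_j$ to $H_j^*$, and it contains $(x_j,\tau_j)$ for large $j$. Since $\omega_0\in\fa^+$, for small $\eta$ we have $c\tau_j\le\sw(H)$ and $|H|\le C\tau_j$ in $D_j$.

By \eqref{polar} and Lemma \ref{lem:U}, $|\cN[Y]|\le CYe^{-c\tau_j}$. Condition \eqref{hypchi} also follows from \eqref{polar}, because $\partial_z\chi\le0$. In $D_j$ we have $\Lambda=\beta(\sigma_1-\sS(H))+O(1)$. So \eqref{harnack} and \eqref{factor} give $V\asymp Y$ if $L$ is large. Thus \eqref{hypY} holds for large $L$.

On $\partial'D_j$, either $\chi=\eta$ or $Y=L$. In the second case $F_1$ is bounded, and $(\omega,b)$ is within $C\sqrt\eta+o(1)$ of $(\omega_\infty,b_\infty)$. If $\eta$ is small enough, $|\log(\sM(\omega,b)/M_\infty)|\le\delta/2$ there. Then $\pm(Y-V)\ge0$ for large $j$, by \eqref{frontV} and \eqref{shift}. Lemma \ref{lem:loc} now gives
\[
\cV_{e^{-\delta}M_\infty}-o(1)\le V\le\cV_{e^{\delta}M_\infty}+o(1)\qquad\text{at }(x_j,\tau_j).
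\]
By \eqref{shift}, both bounds are within $C\delta+o(1)$ of $\cV_{\sM(\omega_j^*,b_j)}(H_j,\tau_j)$. It remains to let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bulk}(ii)]
Let $S(x):=\int_B\log f\,d\nu_x$. This function is harmonic, bounded and Lipschitz. We claim that, if $\tau_j\to\infty$ and $\dist(x_j,o)=o(\tau_j)$, then
\begin{equation}\label{inner}
V(x_j,\tau_j)=\cV_1\big(\sH(x_j),\tau_j\big)+\frac{S(x_j)}{q\beta^2}+o(1).
\end{equation}
Let $\lambda$ be a large constant, and let $\delta,\eta,\eta'>0$ be small, with $\lambda\eta\le1$. Set
\begin{gather*}
Y:=\cV_1(\sH,\tau)+\frac S{q\beta^2}\pm\delta\pm\lambda\Big(\eta-\frac\sz{\tau_j}\Big),\qquad \chi:=\frac{|\sy-\sy(x_j)|^2}{\tau_j^2}+\frac{\tau_j-\tau}{\tau_j},\\
D_j:=\{\tau\le\tau_j,\ \sz\le\eta\tau_j,\ \chi\le\eta'\}.
\end{gather*}
The set $D_j$ is compact, since $\sH-H$ is bounded and $z\ge0$. Condition \eqref{hypchi} holds because $\Delta\sy=0$. For large $j$, in $D_j$ we have
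\[
Y\asymp\tau_j,\qquad |\nabla Y|+|Y_\tau|\le C,\qquad 1+q\Delta Y=\mp\frac{q\beta\lambda}{\tau_j}+O\Big(\frac1{\tau_j}\Big),
\]
with constants independent of $\lambda,\delta,\eta,\eta'$. Hence $\pm\cN[Y]\ge c\lambda-C$, and we fix $\lambda$ so that this is positive. By \eqref{uniform}, $V\asymp Y$ in $D_j$. So \eqref{hypY} holds.

It remains to check the part of $\partial'D_j$ where $\sz=\eta\tau_j$. There $|H/\tau_j-\eta\omega_0|\le\sqrt{\eta'}+o(1)$. If $\eta'$ is small in terms of $\eta$, then $H/\tau$ stays in a compact subset of $\fa^+$. Consequently $\sH=H+o(1)$ and $S=\log f(b)+o(1)$. By part (i) and \eqref{shift},
\[
V=\cV_1(H,\tau)+\frac{\log\sM(\omega^*,b)}{q\beta^2}\Big(1+\frac{|y|^2}{4\sigma_1^2}\Big)+o(1).
\]
Here $|\omega^*-\omega_0|+|y|/\sigma_1\le C\sqrt{\eta'}+o(1)$. If $\eta'$ is also small in terms of $\delta$, we get $\pm(Y-V)\ge0$ on this part of the boundary. Lemma \ref{lem:loc} yields \eqref{inner} up to an error $\delta+\lambda\eta$. We let $\delta,\eta\to0$, and the claim is proved.

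By Lemma \ref{lem:geo}(ii), $\beta\sz-S=\Ent(\nu_x|\nu)-2\la\rho,H_\infty\ra$. We expand $a\sigma_1$ by \eqref{sigma}, and note that $a\sz=\sz/(q\beta)+o(1)$ at $x_j$. Then \eqref{inner} becomes
\begin{equation}\label{inner2}
q\beta^2\,V=\frac\tau q-\gamma\log\tau+C_{X,m}-\Ent(\nu_x|\nu)-\frac{q\beta^2a\,|\sy|^2}{4\sigma_1}+o(1),
\end{equation}
where $C_{X,m}:=\log\kappa+\gamma\log(q\beta)-\gamma+2\la\rho,H_\infty\ra$. Since $q\beta^2V=4m|\rho|^2\,t\,u^q$, for bounded $x$ this is \eqref{entropy}.

The lower bound for $\|u(t)\|_\infty$ follows at once. By \eqref{uniform}, a maximum point of $u(\cdot,t)$ satisfies $z+|y|^2/(4\sigma_1)\le C\log\tau$. It is therefore at distance $o(\tau)$ from $o$, and \eqref{inner2} gives the matching upper bound.
\end{proof}

\section{Application to radial data and to explicit spaces}\label{sec:ex}

We call a datum \emph{radial} if it is $K$-invariant. In rank one the mass of a radial datum determines all the asymptotic quantities above. This fails in higher rank.

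\begin{cor}\label{cor:memory}
Two nonnegative solutions with radial data of equal mass satisfy $\|u(t)-\tilde u(t)\|_{L^1(X)}\to0$. However, let $\ell\ge2$ and let $\omega\ne\omega_0$ be a unit vector of $\fa^+$. Then there are bounded, compactly supported radial data of equal mass such that, along the ray $\exp(r\omega)o$, the ratio of the arrival times has a limit different from $1$.
\end{cor}
\begin{proof}
For radial data $f$ is constant and equal to the mass, so the first claim follows from \eqref{L1}. Moreover $\widehat u_0(\omega,b)$ is the integral of $u_0$ against the spherical function with parameter $|\rho|\omega$. That function is not constant, because $|\rho|\omega$ is not in the Weyl orbit of $\rho$. Choose two data of equal mass for which these integrals differ, and apply \eqref{arrival}.
\end{proof}

\noindent$\bullet$ On $\mathbb H^n$, $n\ge2$, we have $\beta=n-1$, $\gamma=0$ and $B=\mathbb S^{n-1}$. By \eqref{arrival}, the free boundary in the direction $b$ is at distance
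\[
\frac1{n-1}\Big(\frac{\log t}{m-1}+\log\big(\kappa f(b)\big)\Big)+o(1)
\]
from $o$. For constant $f$ this agrees with \cite{V15}. The general case answers the question on non-radial data raised there.

\noindent$\bullet$ On $\mathbb H^3\times\R$ we have $H=(r,y)$, where $r\ge0$ is the hyperbolic distance, and $\beta=2$, $\gamma=\frac12$, $c_X=\pi$. Write $\omega=(\cos\vartheta,\sin\vartheta)$. Then $\mathbf c(-i\omega)^{-1}=\cos\vartheta$, and for radial data
\[
\sM(\omega)=\Big(\cos\frac\vartheta2\Big)^{\frac{3m-1}{m-1}}\int_Xu_0(r,y)\,\frac{\sinh(r\cos\vartheta)}{\sinh r}\,e^{y\sin\vartheta}\,d\mu .
\]
As $r\to\infty$, the free boundary is given by
\[
r+\sqrt{r^2+y^2}+\frac12\log\frac{r+\sqrt{r^2+y^2}}2=\frac{\log t}{m-1}+\log\big(\kappa\,\sM(\omega)\big)+o(1).
\]
On the flat axis $r=0$, estimate \eqref{harnack} places it at
\[
|y|=\frac{\log t}{m-1}-\frac32\log\log t+O(1).
\]
So the propagation is logarithmic in the flat direction too. To leading order it is twice as fast there as in the hyperbolic directions.

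\section{Comments and extensions}

\noindent$\bullet$ The pairs $(\omega,b)$ are the regular points of the Martin boundary of $X$, see \cite{GJT}. The Furstenberg boundary, which carries the bounded harmonic functions, is the part where $\omega=\omega_0$. The free boundary records the transform of $u_0$ at all these points. The $L^1$ profile, the volume and the expansion at a fixed point record only the part where $\omega=\omega_0$. The two boundaries coincide exactly when $\ell=1$.

\noindent$\bullet$ In the time $\tau$ the PME is a reaction-diffusion equation. The term $\frac{\ell-1}2\log\log t$ is then a delay caused by the curvature of the paraboloid, comparable to the one found in \cite{DQZ} for degenerate Fisher-KPP fronts. It does not appear in \eqref{volume}, because the mass spreads over a width $\sqrt{\log t}$ in each of the $\ell-1$ directions of $\fa$ orthogonal to $\rho$, and the two effects cancel.

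\noindent$\bullet$ At bounded distance from the walls, \eqref{harnack} locates the front up to a bounded error, and Theorem \ref{thm:front}(i) identifies its limit as an entire wave. We have no formula for those waves. We also have no rate for the $o(1)$ terms, which come from a compactness argument.

\noindent$\bullet$ The manifolds of \cite{GMV2} have unbounded curvature, so the volume conjecture as posed there is not a case of Theorem \ref{thm:mass}. It would be interesting to know whether \eqref{volume} and \eqref{entropy} extend to all non-flat homogeneous Cartan-Hadamard manifolds. The main missing ingredient is a substitute for \eqref{G1}--\eqref{G2}.

\end{document}
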